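\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\begin{document}

\title{Mixing Time of Shuffles with a Local Move}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We bound the mixing time of an arbitrary shuffle of $n$ cards whose moves
have probabilities bounded below, assuming only that one short combination
of its moves displaces few cards. If this combination displaces at most
$\sqrt n$ cards, then the deck mixes in $n^{4+o(1)}$ steps. If it displaces
at most $0.33n$ cards, then the relaxation time is at most $n^{4+o(1)}$ and
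the diameter is at most $n^{3+o(1)}$. Both occurrences of the exponent $4$
are best possible. The shuffle need not be lazy or reversible.
\end{abstract}
\maketitle

\section{Introduction}

\citet{wilson} proved that the Rudvalis shuffle needs order $n^3\log n$
steps to mix $n$ cards, matching an upper bound of \citet{hildebrand}, and
\citet{jiang} has recently established cutoff. Behind this example stands
a question of Rudvalis, recorded by Wilson: is any shuffle with two equally
likely moves slower? More generally, how slow can a shuffle with a bounded
number of moves be? In this article we determine the worst exponent among
all shuffles that can make a local move, whatever their other moves may be.

A \emph{shuffle} is a probability measure $\mu$ on $S_n$, and its
\emph{moves} are the elements of its support. We always assume that the
moves generate a group $G$ equal to $A_n$ or $S_n$, and in the second case
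that moves of both parities occur. The deck at time $t$ is
$X_t=s_t\cdots s_1$, where the $s_i$ are independent with law $\mu$. Write
$P$ for the transition operator and $\rho_t$ for the law of $X_t$. The
mixing time $\tmix$ is the first $t$ for which
$$\frac12\sum_{x\in G}\Bigl|\rho_t(x)-\frac1{|G|}\Bigr|\le\frac14 .$$

General upper bounds usually come from the diameter of the Cayley graph.
For a lazy symmetric walk, comparison \citep{dsc93} gives a mixing time of
at most the squared diameter times $n\log n$, up to a factor depending on
the probabilities of the moves. \citet{hs} proved a quasipolynomial
diameter bound for every generating set. A bound $n^{O(1)}$ due to Buci\'c,
He and Ku\v cer\'ak is quoted as Theorem~A.17 of arXiv:2612.21244; we have
not seen its proof. The conjectured exponent is $2$ \citep[see][]{emst}.
When one generator displaces at most $0.33n$ cards, \citet{bbs} proved an
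explicit polynomial bound, of degree at least $7$, and \citet{bamberg}
allowed $0.63n$ cards at the price of a larger degree. For two
\emph{random} generators, \citet{hsz} obtained mixing time $n^{3+o(1)}$.

Our approach is to measure a permutation by how far it moves a vector in a
Hilbert space, instead of by its word length. A random word of length $t$
then costs only $\sqrt t$. We run the commutator argument of \citet{bbs}
with this cost, on the chain lifted by its time coordinate. For the mixing
time we take the vector to be $\sqrt{\rho_t}$. Since the entropy of the
deck is bounded, there is a time at which $\rho_t$ is nearly invariant
under many $3$-cycles. We show that this approximate symmetry forces the
entropy to grow, one card at a time.

Throughout, $p>0$ is fixed, $n$ is large, and $c$ and $C$ are positive
constants that depend only on $p$ and may change from line to line.

\begin{theorem}\label{thm:main}
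Suppose that each move of a shuffle has probability at least $p$, and that
some product of at most $n^{3/2}$ moves and inverses of moves displaces
exactly $k$ cards, where $0<k\le0.33n$.
\begin{enumerate}
\item[(a)] With $R=n^4\log^Cn$, we have $\|P^tf\|_2\le2e^{-t/R}\|f\|_2$ for
all $t$ and all functions $f$ on $G$ with mean zero.
\item[(b)] $\tmix\le(n^4+k^2n^3)\exp\bigl(C(\log\log n)^2\bigr)$.
In particular $\tmix\le n^{4+o(1)}$ when $k\le\sqrt n$.
\end{enumerate}
\end{theorem}

An example in Section~\ref{sec:circles} shows that the exponent $4$ cannot
be lowered in either part, even for two equally likely moves and $k=2$.

\begin{corollary}\label{cor:diam}
Under the same hypotheses, the undirected Cayley graph generated by the
moves has diameter at most $(n^{5/2}+kn^2)\,n^{o(1)}\le n^{3+o(1)}$.
\end{corollary}

\section{Lifting the Shuffles}

As in Wilson's treatment of the Rudvalis shuffle, we keep track of the
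number of moves made. A move $s$ is lifted to $(s,1)\in G\times\Z$, and $G$
is identified with $G\times\{0\}$. An element of $G\times\Z$ acts on the
positions $1,\dots,n$ through its first coordinate, and its \emph{support}
is the set of positions that it does not fix. Commutators, and products of
their conjugates, lie in $A_n\times\{0\}$.

Given a unitary representation of $G\times\Z$ and a unit vector $v$, put
$$|w|=\|wv-v\|,\qquad \cE=\max_{s:\,\mu(s)>0}|(s,1)|^2 .$$
We have $|w^{-1}|=|w|$ and $|ww'|\le|w|+|w'|$. If $w_1,\dots,w_N$ are
independent with a common symmetric law, then
\begin{equation}\label{eq:diffusive}
\E|w_1\cdots w_N|^2\le N\,\E|w_1|^2 .
\end{equation}
Indeed $M=\E w_1$ is a self-adjoint contraction, the left side is
$2\langle(1-M^N)v,v\rangle$, and $1-x^N\le N(1-x)$ on $[-1,1]$.

Let $U_t$ be a product of $t$ independent steps, each of which is the
identity with probability $1/2$, and otherwise is $(s,1)^{\pm1}$ with $s$
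drawn from $\mu$ and a fair sign. By \eqref{eq:diffusive},
$\E|U_t|^2\le t\cE$. Call a random permutation \emph{$j$-uniform} if it
sends any $j$ distinct positions to any $j$ distinct positions with a
probability between $1-1/n$ and $1+1/n$ times the uniform value.

\begin{lemma}\label{lem:pairs}
$U_t$ is $1$-uniform for $t\ge Cn^2\log n$, and $2$-uniform for
$t\ge Cn^4\log n$. If $1\le\lambda\le n$ and $t\ge Cn^2\lambda^2$, then
$U_t$ sends a given ordered pair of distinct positions to any given pair
with probability at most $3/(n\lambda)$.
\end{lemma}

\begin{proof}
The argument is standard \citep[see][]{log}. Positions and ordered pairs
follow irreducible lazy symmetric chains $K$, on $N=n$ and $N=n(n-1)$
states, with nonzero transition probabilities at least $p/4$. Let
$\Pi_\theta$ be the spectral projection of $1-K$ onto $(0,\theta]$, and let
$f=\Pi_\theta\delta_x$. As $f$ has mean zero, a simple path joins $x$ to a
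state where $f\le0$. Telescoping $\max(f,0)^2$ along it and using
Cauchy--Schwarz gives $f(x)^2\le C\sqrt\theta\,\|f\|^2$. Since
$f(x)=\|f\|^2$, this says that $\Pi_\theta(x,x)\le C\sqrt\theta$.

Summing over $x$ shows that the spectral gap is at least $c/N^2$, which
gives the first two claims. Integrating over $\theta$ gives
$K^t(x,x)\le1/N+C/\sqrt t$. By Cauchy--Schwarz the same bound holds for
$K^t(x,y)$, which gives the last claim.
\end{proof}

\section{The Commutator Lemmas}

In this section the representation and the vector $v$ are arbitrary. The
permutations that we construct may depend on them, but the constants do
not. The hypothesis of Theorem~\ref{thm:main} provides an element $g_0$
with support of size $k$ and $|g_0|^2\le n^3\cE$.

Let $[g,h]=ghg^{-1}h^{-1}$, let $A=\supp g$, and let $I=A\cap\supp h$. We
use two elementary facts:
\begin{equation}\label{eq:comm}
\supp[g,h]\subseteq I\cup gI\cup hI,\qquad
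\#\supp[g,h]\ge\#\{x\in A: hx\notin A\}.
\end{equation}
The second holds because $ghx=hx\ne hgx$ for each such $x$. In particular,
if $I=\{x\}$ then $[g,h]$ is a $3$-cycle on $\{x,gx,hx\}$.

\begin{lemma}\label{lem:scales}
There is a constant $C_0$ such that for $C_0/n\le\delta\le1/10$, some
$h\in A_n$ has $\delta n/4\le\#\supp h\le\delta n$ and
$|h|^2\le n^4(\log^Cn)\,\cE$.
\end{lemma}

\begin{proof}
We combine two operations on an element $g$ with support $A$ of size
$\alpha n>0$.

\emph{Enlarging.} Suppose that $\alpha\le\delta\le1/10$, and let
$N=\lfloor\delta/\alpha\rfloor$. Let $h$ be a product of $N$ independent
conjugates $Ug^{\pm1}U^{-1}$, with fair signs and $U=U_t$, where $t$ is of
order $n^2\log n$ and $U_t$ is $1$-uniform. Call their supports $A_i$. A
position lying in exactly one $A_i$ is moved by $h$, and
$$\E\sum_{i\ne j}\#(A_i\cap A_j)\le(1+1/n)N^2\alpha^2n\le0.11N\alpha n .$$
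By Markov's inequality and \eqref{eq:diffusive}, some outcome has
$$\frac{\delta n}4\le\#\supp h\le\delta n,\qquad
|h|^2\le\frac{C\delta}\alpha\bigl(|g|^2+n^2(\log n)\,\cE\bigr).$$

\emph{Shrinking.} Suppose that $\alpha\le0.33$ and that $\alpha^2n$ exceeds
a large constant. Let $U=U_t$ be $2$-uniform with $t$ of order
$n^4\log n$, and let $h=[g,UgU^{-1}]$. The overlap $\#(A\cap UA)$ has mean
$(1+O(1/n))\alpha^2n$ and variance $O(\alpha^2n)$, so with probability at
least $0.9$ it is within $0.005\alpha^2n$ of $\alpha^2n$. The number of
$y\in A$ with both $Uy$ and $Ugy$ in $A$ has mean at most
$(1+1/n)\alpha^3n$, so with probability at least $0.58$ it is below
$0.8\alpha^2n$. Also $|U|^2\le3t\cE$ with probability at least $2/3$. These
three events intersect, so by \eqref{eq:comm} some outcome has
$$\frac{\alpha^2n}6\le\#\supp h\le3.02\alpha^2n,\qquad
|h|^2\le C\bigl(|g|^2+n^4(\log n)\,\cE\bigr).$$

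Since $3.02\times0.33<1$, boundedly many shrinkings of $g_0$ and one
enlargement give an element with support of size between $n/40$ and $n/10$,
and with $|\cdot|^2\le Cn^4(\log n)\,\cE$. For general $\delta$ put
$\delta'=\min(1/10,\sqrt\delta/2)$. Shrinking an element with
$\delta'/4\le\alpha\le\delta'$ gives a support of size between $c\delta n$
and $\delta n$. Enlarging then gives an element of $A_n$ with support of
the required size, and the bound on $|\cdot|^2$ has grown by a constant
factor. The map $\delta\mapsto\delta'$ reaches $1/10$ in $O(\log\log n)$
iterations, so the total loss is a power of $\log n$.
\end{proof}

Say that a random $3$-cycle is \emph{$\lambda$-spread} if, for $i=1,2,3$,
any $i$ given positions all lie in its support with probability at most
$C/(n\lambda^{i-1})$.

\begin{lemma}\label{lem:three}
For $100\le\lambda\le n$ there is a $\lambda$-spread random $3$-cycle $z$
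with
$$\E|z|^2\le(n^3+k^2n^2+\lambda^2n^2)(\log^Cn)\,\cE .$$
Moreover, every $3$-cycle $z$ satisfies $|z|^2\le n^4(\log^Cn)\,\cE$.
\end{lemma}

\begin{proof}
We use the following construction, for an element $g$ with support $A$ of
size $m$, and any $\lambda\in[1,n]$. Fix $x_0\in A$ and take
$t=\lceil Cn^2(\lambda^2+\log n)\rceil$. Sample $U$ from the law of $U_t$,
put $x=Ux_0$, and sample $U'$ from the same law conditioned on $U'x_0=x$.
Then $U'$ also has the law of $U_t$. By Lemma~\ref{lem:pairs}, given $U$,
it sends any position other than $x_0$ to any given place with probability
at most $4/\lambda$. Let
$$h=[UgU^{-1},U'gU'^{-1}],\qquad\text{so that}\quad
|h|\le4(|g|+|U|+|U'|).$$
The supports $UA$ and $U'A$ share $x$, and the mean number of other common
points is at most $4m^2/\lambda$. With probability at least $1-4m/\lambda$
we have $U'gx_0\notin UA$, and then $h\ne1$ by \eqref{eq:comm}.

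First we find one $3$-cycle. Suppose that $k\le n/200$, take
$\lambda=200k$, and start from $g_0$. Whenever $m\le k$, Markov's
inequality gives an outcome with $h\ne1$, with at most $16m^2/\lambda$
other common points, and with $|U|^2+|U'|^2\le8t\cE$. If $16m^2<\lambda$
then $h$ is a $3$-cycle. Otherwise $\#\supp h\le96m^2/\lambda$, and we
repeat with $h$ in place of $g$. The quantity $96m/\lambda$ starts below
$1/2$ and is replaced by at most its square, so we stop within
$O(\log\log n)$ rounds, at a $3$-cycle $z_0$ with
$$|z_0|^2\le(n^3+k^2n^2)(\log^Cn)\,\cE .$$
If $k>n/200$, we get the same bound by taking $\lambda=n$ and starting from
the element of Lemma~\ref{lem:scales} with $\delta=1/200$.

Next apply the construction to $g=z_0$, with the $\lambda$ in the
statement. With probability at least $1-36/\lambda>1/2$ the two supports
meet only in $x$, and then $h$ is a $3$-cycle on $\{x,Ugx_0,U'gx_0\}$.
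Before conditioning, each of these three points takes a given value with
probability at most $2/n$. Any two take given values with probability at
most $8/(n\lambda)$, and all three with probability at most
$32/(n\lambda^2)$. So $h$, conditioned on this event, is the required $z$.

Finally, any ordered pair can be carried to any other by fewer than $n^2$
moves. Hence any two positions lie in the support of a conjugate of $z_0$
with $|\cdot|\le|z_0|+2n^2\sqrt\cE$. Given $a,b,c$, take such a conjugate
supported on $\{a,b,d\}$, and if $d\ne c$ take another whose support
contains $c$ and $d$. They generate the alternating group on the union of
their supports, which has at most five points. So $(a\,b\,c)$ is a product
of boundedly many of them.
\end{proof}

\section{The Relaxation Time}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\pi$ be the irreducible representation of $S_n$ with shape $\sigma$,
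other than the trivial and sign representations, and let
$M=\sum_s\mu(s)\pi(s)$. We show that $|\langle Mv,v\rangle|\le1-1/R$ for
every unit vector $v$. Berger's inequality \citep[see][]{pearcy} states
that the numerical radius $r(M)=\sup_{\|v\|=1}|\langle Mv,v\rangle|$
satisfies $r(M^t)\le r(M)^t$. As the norm is at most twice the numerical
radius, we get $\|M^t\|\le2e^{-t/R}$. This suffices: every nontrivial
irreducible representation of $A_n$ occurs in some such $\pi$, and when
$G=S_n$ the sign representation has eigenvalue at most $1-2p$ in modulus.

Fix $v$, and choose $\omega$ of modulus one with
$\langle Mv,v\rangle=\omega|\langle Mv,v\rangle|$. Let
$(g,d)\in G\times\Z$ act as $\omega^{-d}\pi(g)$. Then
$p\cE\le2(1-|\langle Mv,v\rangle|)$, so we must prove
\begin{equation}\label{eq:gap}
n^4(\log^Cn)\,\cE\ge1 .
\end{equation}
We will only test $v$ against elements of $A_n$. These do not see $\omega$
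or the transposition of $\sigma$, so we may assume that the first row of
$\sigma$ is at least as long as its first column. Let its length be $n-j$.

Suppose first that $j>n/(10C_0)$. The sum of all $3$-cycles acts in $\pi$
as the scalar $\sum_\square\operatorname{ct}(\square)^2-\binom n2$, where
the content $\operatorname{ct}(\square)$ of a box is its column minus its
row \citep{ingram}. In reading order, the $i$th box below the first row has
content of modulus at most $\min(i,n-j-1)\le(n-j-1+i)/2$. So the scalar is
smaller than for the trivial representation by at least
$\frac34\sum_{r=n-j}^{n-1}r^2\ge cn^3$. The average of $|z|^2$ over all
$3$-cycles is therefore at least $c$, and Lemma~\ref{lem:three} gives
\eqref{eq:gap}.

Suppose now that $1\le j\le n/(10C_0)$. By Young's rule, $\pi$ occurs in
the functions on $j$-tuples of distinct positions, but not in those on
$(j-1)$-tuples. So we may regard $v$ as a function on $\{1,\dots,n\}^j$
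that vanishes on tuples with a repeated entry, and that sums to zero in each
coordinate. Take $h$ from Lemma~\ref{lem:scales} with $\delta=1/(10j)$. Its
support has size $\alpha n$, with $1/40\le j\alpha\le1/10$. Let
$g=UhU^{-1}$, where $U=U_t$ is $2$-uniform and $t$ is of order $n^4\log n$.

For a tuple $x$, let $x^i$ be obtained by replacing $x_i$ with $gx_i$. Let
$B_i$ be the set of tuples in which $x_i$ and at least one other entry lie
in $\supp g$. Keeping only tuples with exactly one entry in $\supp g$,
$$|g|^2\ge\sum_i\sum_x|v(x^i)-v(x)|^2-\sum_i\sum_{x\in B_i}|v(x^i)-v(x)|^2.$$
We have $\Pr[ga=b]\ge\alpha/n$ for $a\ne b$, and
$\sum_{a,b}|f(a)-f(b)|^2=2n\|f\|^2$ when $f$ sums to zero. So the first
term has mean at least $2j\alpha$. Since $x\mapsto x^i$ permutes $B_i$, the
second term is at most $4\sum_i\sum_{x\in B_i}|v(x)|^2$, whose mean is at
most $5j^2\alpha^2$. Hence
$$\frac1{30}\le2j\alpha-5j^2\alpha^2\le\E|g|^2\le2|h|^2+8t\cE,$$
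which gives \eqref{eq:gap}.
\end{proof}

Applying the bound on $\|M^t\|$ to the action on $5$-tuples, we see that
$X_t$ is $5$-uniform for $t\ge CR\log n$.

\section{The Upper Bound Lemma}

Part (a) by itself gives only $\tmix\le n^{5+o(1)}$. To do better we expose
the cards in turn and follow their conditional entropies, as \citet{morris}
did for shuffles that contain exact random transpositions. Here an
approximate symmetry takes the place of those transpositions. We write $H$
for entropy and $\KL$ for relative entropy, and recall that
$\KL(q\|q')\ge\|\sqrt q-\sqrt{q'}\|^2$.

\begin{lemma}\label{lem:upper}
Let $\kappa$ be the law of a $\lambda$-spread $3$-cycle, and let $Y$ be a
random permutation whose law $\rho$ satisfies
\begin{equation}\label{eq:smooth}
\sum_{z,y}\kappa(z)\min\bigl(\rho(y),\rho(zy)\bigr)\ge\frac12 .
\end{equation}
Let $Z=YV$, where $V$ is $5$-uniform and independent of $Y$. Let $Q$ be a
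set of $m\ge\max(5,n/\lambda)$ positions, and let $\xi$ be a random element
of $Q$ independent of $Z$. Then
$$\log m-H\bigl(Z\xi\bigm|Z|_{Q^c}\bigr)
\le\Bigl(1-\frac c{\log n}\Bigr)\bigl(\log m-H(\xi)\bigr).$$
\end{lemma}

\begin{proof}
Let $q$ be the law of $\xi$, let $\psi=\sqrt q$, and let $\bar q$ be the
conditional law of $Z\xi$ given $Z|_{Q^c}$. For $b\in ZQ$ put
$e(Z,b)=\bigl(\psi(Z^{-1}b)-\sqrt{\bar q(b)}\bigr)^2$. The gain in entropy
is
$$\Gamma=H\bigl(Z\xi\bigm|Z|_{Q^c}\bigr)-H(\xi)=\E\,\KL(Zq\,\|\,\bar q)
\ge\E\sum_{b\in ZQ}e(Z,b).$$
For each $3$-cycle $z$ choose $a_z\in\supp z$, and let $b_z=za_z$. If
$\supp z\subseteq ZQ$, then $zZ$ and $Z$ agree outside $Q$, and so have the
same $\bar q$. Therefore
\begin{equation}\label{eq:triangle}
\bigl(\psi(Z^{-1}a_z)-\psi(Z^{-1}b_z)\bigr)^2\le2e(Z,b_z)+2e(zZ,b_z).
\end{equation}
Call the pair $(z,Z)$ \emph{good} if $\supp z\subseteq ZQ$ and
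$$\Lambda(z,Z):=\kappa\{z':b_{z'}=b_z,\ \supp z'\subseteq ZQ\}\le Km^2/n^3,$$
where $K$ is a large constant. Put $Z=yV$ in \eqref{eq:triangle}, multiply
by $\kappa(z)\min(\rho(y),\rho(zy))$ and by the indicator that $(z,Z)$ is
good, sum over $z$ and $y$, and average over $V$.

On the right, the first term contributes at most $2K(m^2/n^3)\Gamma$. So
does the second, after the substitution $y\mapsto zy$, because $(z,Z)$ is
good exactly when $(z,zZ)$ is.

On the left, fix $z$ and $y$, so that $Z^{-1}$ is $5$-uniform. Condition on
the three preimages of $\supp z$, and suppose that they lie in $Q$. Any
$i\le2$ further positions then lie in $ZQ$ with probability at most
$2(m/n)^i$. Sorting the $z'$ by the number $i$ of their points outside
$\supp z$, the conditional mean of $\Lambda(z,Z)$ is at most
$$C\sum_{i=0}^2\frac{(m/n)^i}{n\lambda^{2-i}}\le\frac{Cm^2}{n^3}.$$
For large $K$, the pair is thus good with conditional probability at least
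$1/2$. By \eqref{eq:smooth}, the left side is at least
$$\frac{c\,(m-2)}{n^3}\sum_{r,r'\in Q}\bigl(\psi(r)-\psi(r')\bigr)^2
\ge\frac{cm^2}{n^3}\sum_{r\in Q}\bigl(\psi(r)-\bar\psi\bigr)^2,$$
where $\bar\psi$ is the average of $\psi$ on $Q$. We conclude that
$\Gamma\ge c\sum_r(\psi(r)-\bar\psi)^2$. The lemma now follows from the
logarithmic Sobolev inequality for the complete graph \citep{dsc96},
$$\log m-H(\xi)\le\frac{\log(m-1)}{1-2/m}
\sum_{r\in Q}\bigl(\psi(r)-\bar\psi\bigr)^2 .\qedhere$$
\end{proof}

\section{The Mixing Time}

Let $D_t=\log|G|-H(X_t)$, which is nonincreasing in $t$. Let
$$T=\bigl\lceil(n^4+k^2n^3)\log^{C_1}n\bigr\rceil,$$
where $C_1$ is a large constant. In particular $X_T$ is $5$-uniform. The
use of entropy increments to control $\sqrt{\rho_t}$, as in the next lemma,
is familiar from the study of harmonic functions \citep{ek,bdky}.

\begin{lemma}\label{lem:step}
Suppose that $5\le m\le n$ and $D_{t_0}\le1+\log m!$, and let
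$m'=\max(5,\lceil\sqrt m\,\rceil)$. Then $D_{t_1}\le1+\log m'!$ for some
$t_1\le C(t_0+T)\log^2n$.
\end{lemma}

\begin{proof}
Let $G\times\Z$ act on $\ell^2(G\times\Z)$ by left translation, and take
$$v(x,t)=\phi(t)\sqrt{\rho_t(x)},$$
where $\phi(t)$ is proportional to $\max(0,T-|t-t_0-T|)$ and
$\sum_t\phi(t)^2=1$. Then $\phi^2\le C/T$ and
$\sum_t(\phi(t+1)-\phi(t))^2\le C/T^2$. Writing $s\rho_t$ for the law of
$sX_t$, we have
$$\sum_s\mu(s)\bigl\|\sqrt{s\rho_t}-\sqrt{\rho_{t+1}}\bigr\|^2
\le\sum_s\mu(s)\KL(s\rho_t\,\|\,\rho_{t+1})=D_t-D_{t+1}.$$
Summing over $t$ gives $\cE\le C(D_{t_0}+1)/T\le Cm(\log n)/T$.

Apply Lemma~\ref{lem:three} with $\lambda=n/m'$. As $\lambda^2\le n^2/m$,
we get a $\lambda$-spread $3$-cycle $z$ with
$$\sum_t\phi(t)^2\,\E\bigl\|\sqrt{z\rho_t}-\sqrt{\rho_t}\bigr\|^2=\E|z|^2
\le\Bigl(n^3+k^2n^2+\frac{n^4}m\Bigr)\frac{m\log^Cn}T\le\frac14,$$
if $C_1$ is large enough. The total variation distance between two laws is
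at most the $\ell^2$ distance between their square roots. So
\eqref{eq:smooth} holds for $\rho=\rho_t$, for some $t\le t_0+2T$, and
Lemma~\ref{lem:upper} applies to a permutation $Z$ with law $\rho_{t+T}$.

For a random permutation $W$, let
$$d_i(W)=\log(n-i+1)-H\bigl(W(i)\bigm|W(1),\dots,W(i-1)\bigr).$$
Suppose that $W$ is independent of $Z$ and that $i\le n-m'$. The positions
$ZW(1),\dots,ZW(i-1)$ are determined by $W(1),\dots,W(i-1)$ together with
the restriction of $Z$ to these points. Conditioning on the latter data can
only lower the entropy of $ZW(i)$. So Lemma~\ref{lem:upper}, with
$\xi=W(i)$ and with $Q$ the set of remaining positions, gives
$$d_i(ZW)\le(1-c/\log n)\,d_i(W).$$
Let $W$ be a product of $\lceil C\log^2n\rceil$ independent copies of $Z$.
Then $d_i(W)\le1/n$ for all $i\le n-m'$, and hence
$$\log|G|-H(W)\le\sum_{i=1}^nd_i(W)\le1+\log m'!\,.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
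Start with $t_0=0$ and $m=n$. After $O(\log\log n)$ applications of
Lemma~\ref{lem:step} we reach $m=5$, so $D_t\le6$ for some
$t\le T\exp(C(\log\log n)^2)$. The density $f=|G|\rho_t$ then satisfies
$\sum_x\rho_t(x)\log^+f(x)\le7$, so the set where $f>e^{56}$ has
$\rho_t$-probability at most $1/8$. The rest of $f$ is bounded. By part
(a), applied to the adjoint of $P^t$, it comes within $1/8$ of a constant
in $L^1$ after $CR$ more steps. The distance from uniformity is then at
most $1/4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diam}]
Apply the theorem to the uniform measure on the moves, their inverses and
the identity, and let $t=\tmix$. The inequality of \citet{carne} and
Varopoulos says that $\rho_t(x)\le2e^{-d^2/(2t)}$ when $x$ is at distance
$d$ from the identity. So the ball of radius $r=\sqrt{2t\log(10|G|)}$ has
$\rho_t$-probability at least $4/5$. It therefore contains more than half
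of $G$, and the diameter is at most $2r$.
\end{proof}

\section{The Two-Circle Shuffle}\label{sec:circles}

We include the following example to show that the exponents in
Theorem~\ref{thm:main} are sharp, and claim no priority for it. Let
$n=2q+1$, and arrange the positions in two circles $\Z/q$ and $\Z/(q+1)$.
Let $a$ advance both circles by one step, and let $b$ exchange their two
zeros. The moves are $a$ and $ba^{-1}$, each with probability $1/2$. They
have opposite parities and their product is $b$, so $k=2$. By the Chinese
remainder theorem, the conjugates of $b$ by powers of $a$ are all the
transpositions between the two circles, so $G=S_n$.

Let $f(x)=e^{2\pi ix/q}$ on the first circle and $f(x)=e^{2\pi ix/(q+1)}$
on the second, and put $\Phi(X)=f(X(u))\overline{f(X(u'))}$ for two fixed
cards $u\ne u'$. The exchange $b$ preserves $\Phi$. The rotations
$a^{\pm1}$ multiply it by $e^{\pm i\theta}$, where $\theta$ depends on the
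state and $|\theta|\le2\pi/q^2$. Thus $P\Phi=\Phi\cos\theta$, and so
$$\|P^t\Phi-\Phi\|_\infty\le2\pi^2t/q^4 .$$
Since $|\Phi|=1$ and the stationary mean of $\Phi$ is $-1/(n-1)$, the
mixing time is at least $cn^4$. For the same reason, part (a) fails if $R$
is replaced by anything of smaller order than $n^4$.

\section{Remarks}

We have not settled the problem for all shuffles. Theorem~\ref{thm:main}
reduces it to a question about a single word: does every bounded generating
set of $A_n$ or $S_n$ have a nontrivial word of length at most $n^{3/2}$
that displaces at most $\sqrt n$ cards? If so, then $4$ is the worst mixing
exponent of any shuffle whose moves have probabilities bounded below.

For $\sqrt n<k\le0.33n$ we have the sharp exponent for the relaxation time,
but our bound on the mixing time rises from $n^{4+o(1)}$ to $n^{5+o(1)}$.
The loss occurs only in the construction of $z_0$ in
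Lemma~\ref{lem:three}, where we wait order $k^2n^2$ steps for two cards to
spread over $k$ relative positions. We expect that the term $k^2n^3$ can be
removed.

\begin{thebibliography}{99}

\bibitem[Babai et~al.(2004)]{bbs}
L.~Babai, R.~Beals, and \'A.~Seress.
On the diameter of the symmetric group: polynomial bounds.
In \emph{Proc.\ 15th ACM-SIAM Symposium on Discrete Algorithms},
1108--1112, 2004.

\bibitem[Bamberg et~al.(2014)]{bamberg}
J.~Bamberg, N.~Gill, T.~Hayes, H.~Helfgott, \'A.~Seress, and P.~Spiga.
Bounds on the diameter of Cayley graphs of the symmetric group.
\emph{J. Algebraic Combin.}, 40:1--22, 2014.

\bibitem[Benjamini et~al.(2015)]{bdky}
I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin.
Disorder, entropy and harmonic functions.
\emph{Ann. Probab.}, 43:2332--2373, 2015.

\bibitem[Carne(1985)]{carne}
T.~K. Carne.
A transmutation formula for Markov chains.
\emph{Bull. Sci. Math.}, 109:399--405, 1985.

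\bibitem[Diaconis and Saloff-Coste(1993)]{dsc93}
P.~Diaconis and L.~Saloff-Coste.
Comparison techniques for random walk on finite groups.
\emph{Ann. Probab.}, 21:2131--2156, 1993.

\bibitem[Diaconis and Saloff-Coste(1996)]{dsc96}
P.~Diaconis and L.~Saloff-Coste.
Logarithmic Sobolev inequalities for finite Markov chains.
\emph{Ann. Appl. Probab.}, 6:695--750, 1996.

\bibitem[Eberhard et~al.(2026)]{emst}
S.~Eberhard, E.~Maini, L.~Sabatini, and G.~Tracey.
Diameter bounds for arbitrary finite groups and applications, 2026.
arXiv:2604.15303.

\bibitem[Erschler and Karlsson(2010)]{ek}
A.~Erschler and A.~Karlsson.
Homomorphisms to $\mathbb R$ constructed from random walks.
\emph{Ann. Inst. Fourier}, 60:2095--2113, 2010.

\bibitem[Helfgott and Seress(2014)]{hs}
H.~Helfgott and \'A.~Seress.
On the diameter of permutation groups.
\emph{Ann. of Math.}, 179:611--658, 2014.

\bibitem[Helfgott et~al.(2015)]{hsz}
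H.~Helfgott, \'A.~Seress, and A.~Zuk.
Random generators of the symmetric group: diameter, mixing time and
spectral gap.
\emph{J. Algebra}, 421:349--368, 2015.

\bibitem[Hildebrand(1990)]{hildebrand}
M.~Hildebrand.
\emph{Rates of Convergence of Some Random Processes on Finite Groups}.
PhD thesis, Harvard University, 1990.

\bibitem[Jiang(2026)]{jiang}
Y.~Jiang.
Cutoff and a Gaussian-shift profile for the Rudvalis shuffle, 2026.
arXiv:2611.01597.

\bibitem[Lyons and Oveis~Gharan(2018)]{log}
R.~Lyons and S.~Oveis Gharan.
Sharp bounds on random walk eigenvalues via spectral embedding.
\emph{Int. Math. Res. Not.}, 2018(24):7555--7605.

\bibitem[Morris(2009)]{morris}
B.~Morris.
Improved mixing time bounds for the Thorp shuffle and $L$-reversal chain.
\emph{Ann. Probab.}, 37:453--477, 2009.

\bibitem[Pearcy(1966)]{pearcy}
C.~Pearcy.
An elementary proof of the power inequality for the numerical radius.
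\emph{Michigan Math. J.}, 13:289--291, 1966.

\bibitem[Wilson(2003)]{wilson}
D.~B. Wilson.
Mixing time of the Rudvalis shuffle.
\emph{Electron. Commun. Probab.}, 8:77--85, 2003.

\bibitem[Ingram(1950)]{ingram}
R.~E. Ingram.
Some characters of the symmetric group.
\emph{Proc. Amer. Math. Soc.}, 1:358--369, 1950.

\end{thebibliography}

\end{document}
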